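\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cS}{\mathcal S}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Dense subgroups of the unitary group, acylindrical hyperbolicity, and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a countable group is isomorphic to a strongly dense subgroup of the unitary group $U(\ell^2)$ if it is acylindrically hyperbolic with trivial finite radical, or if it is Zariski dense in $PSL_n(\R)$. In particular, $U(\ell^2)$ has dense subgroups with Kazhdan's property (T), and $SL_3(\Z)$ is one of them. The same groups have free probability measure preserving actions whose images are dense in the group of all measure preserving transformations. Both results come from a gluing procedure, which forces a group element to act in a prescribed way and keeps the set of non-zero correlations thin. We also show that both conclusions fail for $PSp_{2n}(\Z)$, $n\ge 2$.
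\end{abstract}

\tableofcontents

\section{Introduction}

Recall that the unitary group $U(\ell^2)$ of the separable infinite-dimensional Hilbert space is a Polish group in the strong operator topology. A subgroup is dense if and only if it can move every finite orthonormal system arbitrarily close to every other one of the same size. Similarly, let $\Aut(X,\mu)$ be the group of measure preserving transformations of a standard non-atomic probability space, with the weak topology. A subgroup is dense in it if and only if it can move every finite ordered partition arbitrarily close to every other one with the same distribution. We are interested in the following problem: which countable groups occur as such subgroups?

Density is far stronger than irreducibility. If a representation has dense image, then every unit vector has a dense orbit in the sphere, and all symmetric and exterior powers are irreducible as well. In the measure preserving setting, density implies that the Koopman representation on $L^2_0(X,\mu)$ is irreducible \cite{Gla}. Vershik \cite[Problem 4]{Ver} asked when this last property holds, and dense subgroups are among the few sources of examples; see \cite{DG}.

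It is not hard to produce dense subgroups when no relations are prescribed. For instance, $U(\ell^2)$ and $\Aut(X,\mu)$ are both topologically $2$-generated \cite{Pra,KR}. The difficulty is to embed a given group, especially a rigid one, and property (T) is the natural test case. Cornulier \cite{Cor} determined the connected Lie groups that have a dense finitely generated Kazhdan subgroup. The groups $U(\ell^2)$ and $\Aut(X,\mu)$ satisfy the obvious necessary condition: they have finite Kazhdan sets, by theorems of Bekka \cite{Bek03} and Ibarluc\'ia \cite{Iba}. As far as we are aware, it was not known whether either of them has a dense countable Kazhdan subgroup.

More is known for automorphism groups of countable structures. Hull and Osin \cite{HO} proved that every countable acylindrically hyperbolic group with trivial finite radical embeds densely in $Sym(\mathbb N)$. Fima, Le Ma\^itre, Melleray, and Moon \cite{FLMM} embedded many groups acting on trees densely in isometry groups of countable Urysohn spaces. A dense subgroup of $Sym(\mathbb N)$ is encoded by a point stabilizer. This is of no direct help for $U(\ell^2)$, since a representation induced from a proper subgroup permutes the summands of an orthogonal decomposition and never has dense image.

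A group $G$ is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osi}. It then has a largest finite normal subgroup $K(G)$, the \emph{finite radical} \cite{DGO}. Our main result is the following.

\begin{thm}\label{main}
Let $G$ be a countable group satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] $G$ is acylindrically hyperbolic and $K(G)=\{1\}$.
\item[(b)] $G$ is a Zariski dense subgroup of $PSL_n(\R)$ for some $n\ge 2$.
\end{enumerate}
Then $G$ is isomorphic to a dense subgroup of $U(\ell^2)$. The same is true for the orthogonal group of the real Hilbert space $\ell^2$.
\end{thm}

Condition (a) holds for non-elementary hyperbolic groups without non-trivial finite normal subgroups, for mapping class groups of closed surfaces of genus at least $3$, and for $Out(F_n)$, $n\ge 3$ (see \cite[Section 4]{HO}). Condition (b) holds for all lattices in $PSL_n(\R)$. The case of $SL_3(\Z)$ should be compared with its rigidity in finite von Neumann algebras: by \cite{Bek07}, a representation of this group that generates a finite factor either has finite image or is quasi-equivalent to the regular representation.

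Our second theorem is a non-linear counterpart of the first.

\begin{thm}\label{pmp}
Every group $G$ as in Theorem \ref{main} has an essentially free measure preserving action on a standard non-atomic probability space $(X,\mu)$ whose image is dense in $\Aut(X,\mu)$.
\end{thm}

We list some consequences, which are proved in Section 5.

\begin{cor}\label{maincor}
\begin{enumerate}
\item[(a)] Each of the groups $U(\ell^2)$ and $\Aut(X,\mu)$ contains a dense finitely presented subgroup with property (T).
\item[(b)] For a countable acylindrically hyperbolic group $G$, the following are equivalent: $G$ embeds densely in the projective unitary group $PU(\ell^2)$; $G$ embeds densely in $\Aut(X,\mu)$; $K(G)=\{1\}$.
\item[(c)] Every group as in Theorem \ref{main} has an essentially free action whose Koopman representation on $L^2_0$ is irreducible and whose self-joinings are convex combinations of the diagonal joining and the product joining.
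\end{enumerate}
\end{cor}

One might expect $PSL_n(\R)$ to be replaceable by any non-compact simple Lie group with trivial center. This is not so.

\begin{prop}\label{Sp}
For $n\ge 2$, the group $PSp_{2n}(\Z)$ is not isomorphic to a dense subgroup of $U(\ell^2)$ or of $\Aut(X,\mu)$.
\end{prop}

In Section 2 we introduce thin families of subsets of a group and construct them for the groups in Theorem \ref{main}. Sections 3 and 4 establish the conclusions of Theorems \ref{main} and \ref{pmp} for every countable group with a thin family. Section 5 contains the proofs of Corollary \ref{maincor} and Proposition \ref{Sp}. We do not obtain a description of all countable dense subgroups, and some remaining questions are collected in Section 6.

\section{Preliminaries on thin families}

\paragraph{2.1. Reduced words.}
Throughout the paper $G$ is a countable group. We call $S\subseteq G$ \emph{symmetric} if $1\in S=S^{-1}$. Given a symmetric set $S$ and $w\in G$, a \emph{reduced $(S,w)$-word} of length $m\ge 1$ is a formal expression
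\begin{equation}\label{word}
s_0w^{\e_1}s_1\cdots w^{\e_m}s_m,\qquad s_i\in S,\quad \e_i\in\{\pm1\},
\end{equation}
in which $s_i\ne 1$ whenever $0<i<m$ and $\e_i=-\e_{i+1}$. Let $S[w]$ be the union of $S$ and the set of elements represented by these words. It is again symmetric.

\begin{defn}\label{thin}
A non-empty family $\cS$ of symmetric subsets of $G$ is a \emph{thin family} if the following conditions hold.
\begin{enumerate}
\item[(T$_1$)] $DSD\in\cS$ for every $S\in\cS$ and every finite symmetric $D\subseteq G$.
\item[(T$_2$)] For every $S\in \cS$ and every finite $F\subseteq G$, there is $w\in G$ such that $S[w]\in\cS$, every element of $G$ is represented by only finitely many reduced $(S,w)$-words, and no element of $F$ is represented by any.
\end{enumerate}
\end{defn}

Note that a group with a thin family is infinite: for $F=\{1\}$ the element $w$ has infinite order. We say that $x,y\in G$ are \emph{$S$-adjacent} if $x^{-1}y\in S$. This relation is reflexive, symmetric, and left invariant.

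\begin{lem}\label{powers}
Let $\cS$ be a thin family, $S\in\cS$, and $g\in G\setminus\{1\}$. Then there is $w\in G$ such that no two terms of the sequence $w,\, gw,\, w^2,\, gw^2,\ldots$ are $S$-adjacent.
\end{lem}

\begin{proof}
Let $D=\{1,g^{\pm1}\}$ and apply (T$_2$) to $DSD$ and $F=\{1\}$. An adjacency would give $w^ks=1$ or $w^{-i}g^{\pm1}w^js=1$, where $k\neq 0$, $i,j\ge1$, and $s\in S$. In both cases the left-hand side is a reduced $(DSD,w)$-word.
\end{proof}

\paragraph{2.2. Bonds and chains.}
In this subsection we fix $S\in \cS$, a finite symmetric set $F$, and an element $w$ provided by (T$_2$). ``Adjacent'' means $S$-adjacent.

To each $\gamma\in G$ we associate a \emph{bond} $e_\gamma$ with two \emph{ends}, $(\gamma,0)$ and $(\gamma,1)$. The \emph{position} of the end $a=(\gamma,i)$ is $[a]=\gamma w^i$, and $\bar a$ denotes the other end of the same bond. Adjacency of an end to an end, or to an element of $G$, refers to positions. Two different ends may have the same position, but then their second coordinates differ. The group $G$ acts on bonds and ends by left multiplication.

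A \emph{chain} is a sequence of ends $c=(a_1,\ldots,a_m)$, $m\ge 1$, such that for every $i<m$ the ends $\bar a_i$ and $a_{i+1}$ are \emph{adjacent and distinct}. One should think of crossing a bond from $a_i$ to $\bar a_i$ and then jumping to $a_{i+1}$. We call $a_1$ the \emph{entrance} and $\bar a_m$ the \emph{exit} of $c$. The chain \emph{goes from $x$ to $y$} if its entrance is adjacent to $x$ and its exit is adjacent to $y$. In this case the reverse chain $(\bar a_m,\ldots,\bar a_1)$ goes from $y$ to $x$.

Let $E$ be a set of bonds. An \emph{end of $E$} is an end of one of its bonds, and a \emph{leaf} of $E$ is an end of $E$ that is adjacent to no other end of $E$. For a finite set $K\subseteq G$, let $E_K$ be the set of bonds that lie on chains going from an element of $K$ to an element of $K$. Let $K^+$ consist of $K$ and the positions of all ends of $E_K$.

\begin{lem}\label{chains}
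\begin{enumerate}
\item[(a)] For $x,y\in G$ there are finitely many chains from $x$ to $y$, and there are none unless $x^{-1}y\in S[w]\setminus F$. In particular, $E_K$ is finite for every finite $K$.
\item[(b)] The two ends of a bond are not adjacent, and no chain uses a bond twice.
\item[(c)] If $E$ is finite, then every bond of $E$ lies on a chain in $E$ whose entrance and exit are leaves of $E$.
\item[(d)] If $E$ is finite, $e\in E$, and $E\ne\{e\}$, then some leaf of $E$ is not an end of $e$.
\item[(e)] Let $K,L\subseteq G$ be finite and $K^{-1}L\cap S[w]=\emptyset$. Then $E_{K\cup L}=E_K\sqcup E_L$, and no element of $K^+$ is adjacent to an element of $L^+$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Given a chain from $x$ to $y$, let $\e_i=1$ if the second coordinate of $a_i$ is $0$, and $\e_i=-1$ otherwise. Then $[\bar a_i]=[a_i]w^{\e_i}$. Put
$$
s_0=x^{-1}[a_1],\qquad s_i=[\bar a_i]^{-1}[a_{i+1}]\quad (0<i<m),\qquad s_m=[\bar a_m]^{-1}y .
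$$
If $\e_i=-\e_{i+1}$, then the distinct ends $\bar a_i$ and $a_{i+1}$ have the same second coordinate, so $s_i\ne1$. Thus we obtain a reduced word representing $x^{-1}y$. This word and $x$ determine the chain, so (a) follows from (T$_2$).

(b) Since $1\in F$, no chain goes from an element to itself. If $a$ and $\bar a$ were adjacent, $(a)$ would be such a chain. Now let $i<j$. If $a_j=a_i$, then $(a_i,\ldots,a_{j-1})$ goes from $[a_i]$ to itself. If $a_j=\bar a_i$, then $j>i+1$ and $(a_{i+1},\ldots,a_{j-1})$ goes from $[\bar a_i]$ to itself.

(c) By (b), there is a longest chain in $E$ through the given bond. If its entrance or exit were not a leaf, it could be extended.

(d) Apply (c) to a bond different from $e$. If the chain has length one, its entrance is the required leaf. Otherwise its entrance and exit belong to different bonds by (b).

(e) There is no chain from $K$ to $L$ by (a), so $E_{K\cup L}=E_K\cup E_L$. Suppose that a bond lies both on a chain from $K$ to $K$ and on a chain from $L$ to $L$. After reversing one of them we may assume that they cross it in the same direction. Following the first chain up to this bond and the second one afterwards, we get a chain from $K$ to $L$. Hence $E_K\cap E_L=\emptyset$.

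By truncating and reversing chains we see that every end of $E_K$ is the exit of a chain starting from $K$, and every end of $E_L$ is the entrance of a chain going to $L$. If two such ends are adjacent, the two chains can be concatenated, since the ends are distinct. This gives a chain from $K$ to $L$. We get the same contradiction if an end of $E_K$ is adjacent to an element of $L$, or an end of $E_L$ to an element of $K$. Finally, no element of $K$ is adjacent to an element of $L$ because $S\subseteq S[w]$.
\end{proof}

\paragraph{2.3. Thin families in acylindrically hyperbolic groups.}
Call a symmetric generating set $A$ of a group $H$ \emph{good} if the Cayley graph $\Gamma(H,A)$ is hyperbolic and the action of $H$ on it is acylindrical and non-elementary. Every acylindrically hyperbolic group has a good generating set \cite[Theorem 1.2]{Osi}. Subgroups contained in a good generating set are the small subgroups of Hull and Osin. The argument in this subsection is that of \cite[Propositions 2.12 and 3.1]{HO}, carried out for subsets instead of subgroups.

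We write $C\h(H,Z)$ if the subgroup $C$ is hyperbolically embedded in $H$ with respect to $Z\subseteq H$ in the sense of \cite{DGO}. In this case the Cayley graph $\Gamma(H,Z\sqcup C)$ is hyperbolic. We use the following known results.

\begin{enumerate}
\item[(H$_1$)] If $A$ is a good generating set of $G$, then $C\h (G,A)$ for some infinite virtually cyclic subgroup $C$, and consequently $C\h(G\ast\la t\ra, A\cup\{t^{\pm1}\})$. See \cite[Section 3]{Hul}, \cite[Proposition 4.35]{DGO}, and the beginning of the proof of \cite[Proposition 3.1]{HO}.

\item[(H$_2$)] Let $C\h(H,Z)$ and fix constants $\lambda$ and $c$. There is $Y\supseteq Z$ such that $C\h(H,Y)$, the action of $H$ on $\Gamma(H,Y\sqcup C)$ is acylindrical, and $Y$ contains every element that is joined to $1$ in $\Gamma(H,Z\sqcup C)$ by a $(\lambda,c)$-quasi-geodesic labelled by a word in $Z$.

This combines \cite[Lemma 4.5 and Theorem 5.4]{Osi}, in the form given in \cite[Lemmas 2.13 and 2.14]{HO}. One takes for $Y$ the set of all $y$ with no $(1,y;D)$-separating coset, where $D$ is large. Every $(\lambda,c)$-quasi-geodesic from $1$ to $y$ penetrates each such coset, while a path labelled in $Z$ penetrates none.

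\item[(H$_3$)] If $C\h(H,Y)$ is infinite and $a\in H\setminus C$, then some element of $aC$ is loxodromic on $\Gamma(H,Y\sqcup C)$ \cite[Corollary 6.12]{DGO}. An acylindrical action with a loxodromic element is non-elementary unless the group is virtually cyclic \cite[Theorem 1.1]{Osi}.

\item[(H$_4$)] Let $B$ be a good generating set of $H$. Let $G\le H$ act non-elementarily on $\Gamma(H,B)$ and normalize no non-trivial finite subgroup of $H$. Then for all $t\in H$ and $N\in\mathbb N$ there is $w\in G$ such that the quotient map $H\to H/\la\!\la t^{-1}w\ra\!\ra$ is injective on the ball of radius $N$ in $\Gamma(H,B)$ and sends $B$ into a good generating set. This is Hull's theorem \cite[Theorem 7.1]{Hul}, in the form \cite[Theorem 3.6]{HO}.
\end{enumerate}

\begin{prop}\label{ah}
Let $G$ be acylindrically hyperbolic with $K(G)=\{1\}$. Then the symmetric subsets of good generating sets of $G$ form a thin family.
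\end{prop}

\begin{proof}
Let $S$ be a symmetric subset of a good generating set $A$. If $D$ is finite and symmetric, then $DSD$ is bounded in $\Gamma(G,A)$. Hence $A\cup DSD$ is good, which gives (T$_1$).

To prove (T$_2$), let $H=G\ast\la t\ra$ and $Z=A\cup\{t^{\pm1}\}$, and take $C\le G$ as in (H$_1$). Let $L\subseteq H$ be the set of elements represented by reduced $(S,t)$-words. By the normal form theorem, different reduced words represent different elements, and $L\cap G=\emptyset$. A subword of a reduced word that contains $k$ letters $t^{\pm 1}$ has at most $2k+1$ letters, and it represents an element of length at least $k$ with respect to $Z\cup C$. Thus reduced words label $(2,1)$-quasi-geodesics in $\Gamma(H,Z\sqcup C)$. By (H$_2$), there is $Y\supseteq Z\cup L$ such that $C\h(H,Y)$ and $H$ acts acylindrically on the hyperbolic graph $\Gamma(H,B)$, where $B=Y^{\pm1}\cup C$.

Since $G$ is not virtually cyclic, $G\ne C$, and (H$_3$) shows that $G$ acts non-elementarily on $\Gamma(H,B)$. A non-trivial finite subgroup of $H$ fixes a unique vertex of the Bass--Serre tree of $G\ast\la t\ra$. If $G$ normalizes the subgroup, then $G$ fixes this vertex, so the subgroup lies in $G$ and is normal there. This is impossible as $K(G)=\{1\}$.

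We can therefore apply (H$_4$), choosing the ball so that it contains $L\cup F$. The quotient map is the retraction $H\to G$ sending $t$ to some $w\in G$. It is injective on $L\cup F$, so different reduced $(S,w)$-words represent different elements of $G$, none of which lies in $F$. The set $S[w]$ is the image of $S\cup L\subseteq B$, and hence lies in a good generating set.
\end{proof}

\paragraph{2.4. Thin families in linear groups.}
Let $G$ be Zariski dense in $PSL_n(\R)$, $n\ge2$. We use projective ping-pong, in the tradition of the constructions of maximal subgroups in \cite{MS,GG}. Elements of $G$ are regarded as matrices defined up to sign, and all statements about matrices and unit vectors below are understood up to sign. We put
$$
\hat g=\frac{g}{\|g\|},\qquad \kappa(g)=\frac{\|\Lambda^2g\|}{\|g\|^2},
$$
and equip $\mathbb P(\R^n)$ with the metric $\|x\wedge y\|/(\|x\|\,\|y\|)$. A \emph{flag} is a pair $(v,f)$ of orthogonal unit vectors. The group $G$ acts on flags by $(v,f)\mapsto (gv,(g^{-1})^Tf)$, followed by normalization. The map $(v,f)\mapsto vf^T$ embeds the compact space of flags equivariantly in $\mathbb P(\mathfrak{sl}_n)$.

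We need three standard facts.
\begin{itemize}
\item $G$ contains an element $h$ whose eigenvalues have pairwise distinct absolute values \cite[Chapter 6]{BQ}.
\item If the support of a probability measure on $GL(V)$ generates a strongly irreducible and proximal semigroup, then there is a unique stationary probability measure on $\mathbb P(V)$ \cite[Proposition 4.7]{BQ}.
\item If, moreover, the measure on $GL(V)$ has a finite exponential moment, then there are $C,\delta>0$ such that the stationary measure of the $r$-neighborhood of every hyperplane is at most $Cr^\delta$ (Guivarc'h; see \cite[Theorem 14.1]{BQ}).
\end{itemize}

Take a probability measure with a finite exponential moment whose set of atoms is the preimage of $G$ in $SL_n(\R)$. The representations on $\R^n$, on its dual, and on $\mathfrak{sl}_n$ are strongly irreducible, and $h$ is proximal in each of them. We obtain a unique stationary measure $\nu$ on the space of flags, and constants $C,\delta>0$, with the following properties.
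\begin{enumerate}
\item[(L$_1$)] Every orbit closure in the space of flags contains the support of $\nu$.
\item[(L$_2$)] For every unit vector $u$, both $\nu\{|\la v,u\ra|\le r\}$ and $\nu\{|\la f,u\ra|\le r\}$ are at most $Cr^\delta$.
\item[(L$_3$)] For every $g\in G\setminus\{1\}$, we have $\la f,gv\ra\ne0$ for $\nu$-almost all $(v,f)$.
\end{enumerate}
Here (L$_1$) holds because every orbit closure carries a stationary measure. For (L$_3$), note that $\la f,gv\ra={\rm tr}(g\,vf^T)$ and that ${\rm tr}(g\,\cdot)$ is a non-zero functional on $\mathfrak{sl}_n$ when $g$ is not scalar.

Call $Z\subseteq\mathbb P(\R^n)$ \emph{negligible} if its $\delta$-dimensional Hausdorff measure is zero. Negligible sets are preserved by projective transformations and countable unions. If $Z$ is negligible, then covering it by balls and using (L$_2$) we see that, for $\nu$-almost all $(v,f)$, neither $v$ nor $f$ is orthogonal to a point of $Z$.

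For $S\subseteq PSL_n(\R)$, let $\partial S$ be the set of limits of sequences $\hat s_k$, where the elements $s_k\in S$ are pairwise distinct. If
\begin{equation}\label{sum}
\sum_{s\in S}\kappa(s)^\delta<\infty,
\end{equation}
then $\partial S$ consists of matrices of rank one. In this case we denote by $Z(S)\subseteq \mathbb P(\R^n)$ the set of their images.

\begin{prop}\label{lin}
The symmetric sets $S\subseteq G$ that satisfy (\ref{sum}) and for which $Z(S)$ and $Z(S^T)$ are negligible form a thin family.
\end{prop}

\begin{proof}
The family contains $\{1\}$. Multiplication by a fixed matrix changes $\kappa$ by a bounded factor. For finite $D$ we have $Z(DSD)=D\,Z(S)$, and similarly for transposes. This proves (T$_1$). We now fix $S$ in the family and a finite set $F$, and verify (T$_2$).

{\it Step 1: the choice of $w$.} For $\nu\otimes\nu$-almost every pair of flags $(v_1,f_1)$, $(v_{-1},f_{-1})$, we have $\la f_i,av_j\ra\ne0$ for all $a\in\hat S\cup\partial S$ and $i,j\in\{\pm1\}$, except when $a=1$ and $i=j$. For $a\in\partial S$ this follows from the negligibility of $Z(S)$ and $Z(S^T)$. For the countably many $a\in\hat S$ it follows from (L$_3$) if $i=j$, and from (L$_2$) if $i\ne j$. The set $\hat S\cup\partial S$ is compact and $1$ is isolated in it. Hence there are $c\in(0,1)$ and an open set of pairs of flags, meeting the support of $\nu\otimes\nu$, on which
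\begin{equation}\label{trans}
|\la f_i,\hat sv_j\ra|\ge c\qquad\text{for all $s\in S$ and all $i,j$, unless $s=1$ and $i=j$.}
\end{equation}

As $N\to\infty$, the normalizations of $h^N$ and $h^{-N}$ tend to $v_+f_-^T$ and $v_-f_+^T$, respectively, for some flags $(v_+,f_+)$ and $(v_-,f_-)$. By (L$_1$) there are $g_1,g_2\in G$ such that the flags $(v_1,f_1)=g_1(v_+,f_+)$ and $(v_{-1},f_{-1})=g_2(v_-,f_-)$ satisfy (\ref{trans}). Let $w=g_1h^Ng_2^{-1}$, let $W_\e$ be the normalization of $w^\e$, and let $\theta=\max\kappa(w^{\pm1})$. Then $\theta\to0$ as $N\to\infty$, and for large $N$ we have
\begin{equation}\label{close}
\|W_\e-v_\e f_{-\e}^T\|\le c^2/8,\qquad \e=\pm1.
\end{equation}

{\it Step 2: estimates for reduced words.} Let $U_\e$ be the set of unit vectors within distance $c/2$ of $\pm v_\e$. Say that a triple $(\e,s,\e')$ with $s\in S$ is \emph{allowed} if $s\ne1$ or $\e=\e'$. For an allowed triple and $x\in U_{\e'}$, (\ref{trans}) gives $|\la f_{-\e},\hat sx\ra|\ge c/2$. Together with (\ref{close}) this yields
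\begin{equation}\label{pp}
\|\hat sx\|\ge c/2,\qquad \|W_\e\hat sx\|\ge c/4,\qquad \frac{W_\e\hat sx}{\|W_\e\hat sx\|}\in U_\e .
\end{equation}
The first inequality holds for all $s\in S$ and $x\in U_1\cup U_{-1}$, since we may take $\e=\e'$.

Let $p$ be the reduced word (\ref{word}) and let $M_p=\hat s_0W_{\e_1}\hat s_1\cdots W_{\e_m}\hat s_m$. We use the same letter $p$ for the element that the word represents. Call $x$ \emph{admissible for $p$} if $x\in U_\e$ for some $\e$ such that $(\e_m,s_m,\e)$ is allowed. All vectors in $U_{\e_m}$ are admissible. By (\ref{pp}), $\|M_px\|\ge(c/4)^{m+1}$ for admissible $x$. On the other hand, $\|\Lambda^2M_p\|\le\theta^m\prod_i\kappa(s_i)$. Let $Z_p\subseteq\mathbb P(\R^n)$ be the compact set of directions of the vectors $px$ with $x$ admissible. Then both $\kappa(p)$ and the diameter of $Z_p$ are at most
$$
b(p)=(4/c)^{2m+2}\,\theta^m\prod_{i=0}^m\kappa(s_i).
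$$
If $\Sigma$ denotes the sum (\ref{sum}), then
\begin{equation}\label{series}
\sum_p b(p)^\delta\le\sum_{m\ge1}2^m(4/c)^{(2m+2)\delta}\theta^{m\delta}\Sigma^{m+1},
\end{equation}
where $p$ ranges over all reduced words. The right-hand side tends to $0$ with $\theta$. Fix $N$ so large that (\ref{close}) holds and (\ref{series}) is finite and smaller than $\kappa(g)^\delta$ for every $g\in F$. Then no reduced word represents an element of $F$, every element is represented by finitely many, and $S[w]$ satisfies (\ref{sum}).

{\it Step 3: the limit set.} Let $Z_\infty$ be the set of points that lie in $Z_p$ for infinitely many $p$. It is negligible since (\ref{series}) converges. We claim that
\begin{equation}\label{lim}
Z(S[w])\subseteq G\cdot Z(S)\ \cup\ Z_\infty .
\end{equation}
Let $p_k\in S[w]$ be pairwise distinct and $\hat p_k\to uu'^T$. If infinitely many $p_k$ lie in $S$, then $\R u\in Z(S)$. So we may assume that the $p_k$ are reduced words with the same last sign $\e$. Choose $x\in U_\e$ with $\la u',x\ra\ne0$. Then the direction of $p_kx$ tends to $\R u$. We read the words $p_k$ from the left and pass to subsequences, so that each successive letter is either independent of $k$ or takes pairwise distinct values. There are two cases.

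Suppose that at some stage $p_k=q\,s^{(k)}r_k$, where $q$ is a fixed initial segment and the letters $s^{(k)}\in S$ are pairwise distinct. Here $q$ and $r_k$ may be empty. By (\ref{pp}), the normalization $y_k$ of $r_kx$ lies in $U_1\cup U_{-1}$, and $\|\hat s^{(k)}y_k\|\ge c/2$. Along a subsequence, $\hat s^{(k)}\to a\in\partial S$ and $y_k\to y$ with $ay\ne0$. Hence $\R u=\R\,qay\in qZ(S)$.

Otherwise, for every $j$ there is a reduced word $p$ of length $j$ that is a proper initial segment of infinitely many $p_k$. For these $k$, the direction of $p_kx$ lies in $Z_p$ by (\ref{pp}). Thus $\R u\in Z_p$, and as $j$ is arbitrary, $\R u\in Z_\infty$.

This proves (\ref{lim}), so $Z(S[w])$ is negligible. Conditions (\ref{trans}) and (\ref{close}) also hold for $S^T$ and $w^T$, with the flags $(f_{-\e},v_{-\e})$ in place of $(v_\e,f_\e)$. Since $S[w]^T=S^T[w^T]$ and transposition preserves $\kappa$, the same argument shows that $Z(S[w]^T)$ is negligible.
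\end{proof}

\section{Unitary representations with dense image}

\paragraph{3.1. Outline of the proof.}
In this section $G$ is a group with a thin family $\cS$, and $\K$ is $\R$ or $\mathbb C$. Let $\phi\colon G\to\K$ be positive definite with $\phi(1)=1$. It defines a positive semidefinite form on the group algebra $\K[G]$ by $\la x,y\ra_\phi=\phi(y^{-1}x)$ for $x,y\in G$. We denote the associated Hilbert space by $H_\phi$ and use the same notation for an element of $\K[G]$ and its image in $H_\phi$. Left multiplication gives a representation of $G$ on $H_\phi$. Let $\mathcal P_0$ be the set of those $\phi$ whose support is contained in a member of $\cS$. For example, $\mathcal P_0$ contains the characteristic function of $\{1\}$.

Given $\phi\in\mathcal P_0$ and orthonormal systems $(\xi_i)$ and $(\eta_i)$ in $\K[G]$, we want to perturb $\phi$ within $\mathcal P_0$ so that $w\xi_i=\eta_i$ for some $w\in G$. To keep the form invariant we must identify $\gamma w\xi_i$ with $\gamma\eta_i$ for all $\gamma\in G$ at once. Each of these identifications is a bond, and the new inner product is the sum of the correlations transmitted along all chains. Theorem \ref{main} then follows by a Baire category argument.

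On free groups, positive definite functions can be built by extension along the Cayley tree, as in the work of Bo\.zejko \cite{Boz} and Bakonyi and Timotin \cite{BT}. Our groups need not act on trees, and the main point is to prove positivity without one. We do this for finitely many bonds at a time, by removing leaves.

\paragraph{3.2. The gluing step.}

\begin{prop}\label{glue}
Let $\phi\in\mathcal P_0$ and let $F\subseteq G$ be finite. Let $\xi_1,\ldots,\xi_k$ and $\eta_1,\ldots,\eta_k$ be two systems in $\K[G]$, each orthonormal in $H_\phi$. Then there are $\psi\in\mathcal P_0$ and $w\in G$ such that $\psi=\phi$ on $F$ and $\|w\xi_i-\eta_i\|_\psi=0$ for all $i$.
\end{prop}

\begin{proof}
We may assume that $F$ is symmetric. Let $S_0\in\cS$ contain the support of $\phi$, let $D$ be a finite symmetric set containing the supports of all $\xi_i$ and $\eta_i$, and let $S=DS_0D$. Choose $w$ by (T$_2$) for $S$ and $F$. We use the terminology of Section 2.2.

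For every end $a$ we define an isometry $J_a\colon\K^k\to H_\phi$. It sends the $i$-th basis vector to $\gamma\eta_i$ if $a=(\gamma,0)$, and to $\gamma w\xi_i$ if $a=(\gamma,1)$. The range of $J_a$ lies in the span of $[a]D$. If $x$ and $y$ are not adjacent, then the spans of $xD$ and $yD$ are orthogonal. Therefore
\begin{equation}\label{orth}
J_a^*J_b=0\ \text{ unless $a,b$ are adjacent},\qquad J_a^*x=0\ \text{ unless $a,x$ are adjacent}.
\end{equation}
Put $T_a=J_{\bar a}J_a^*$, and $T_c=T_{a_m}\cdots T_{a_1}$ for a chain $c=(a_1,\ldots,a_m)$. For a finite set of bonds $E$, define
$$
B_E=1+\sum_{c\ \text{a chain in}\ E}T_c .
$$
The sum is finite by Lemma \ref{chains} (b), so $B_E$ is a bounded operator on $H_\phi$. By (\ref{orth}), a product $T_{a_m}\cdots T_{a_1}$ in which $a_{i+1}\ne\bar a_i$ for all $i$ vanishes unless $(a_1,\ldots,a_m)$ is a chain.

\medskip
{\it Claim 1. The operator $B_E$ is self-adjoint and positive semidefinite.}

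We use induction on $|E|$, starting from $B_\emptyset=1$. If $E\ne\emptyset$, it has a leaf $a$ by Lemma \ref{chains} (c). Let $E'$ be obtained from $E$ by removing the bond of $a$. Write $B=B_{E'}$ and $T=T_a$, so that $T^*=T_{\bar a}$, and let $\Pi=T^*T=J_aJ_a^*$. The projection $\Pi$ annihilates the range of $J_b$ for every end $b\neq a$ of $E$. Hence
\begin{equation}\label{leaf}
\Pi B=B\Pi=\Pi,\qquad \Pi T=T^*\Pi=0 .
\end{equation}
Since $a$ is a leaf, it can occur in a chain in $E$ only as the first term, and $\bar a$ can occur only as the last term. Expanding $(1+T^*)B(1+T)$, we thus obtain all terms of $B_E$, some terms equal to zero, and the one additional term $T^*T$. Using (\ref{leaf}), we conclude that
$$
B_E=(1+T^*)B(1+T)-\Pi=(1+T-\Pi)^*\,B\,(1+T-\Pi).
$$
This completes the induction.

\medskip
{\it Claim 2. $B_EJ_a=B_EJ_{\bar a}$ for every end $a$ of $E$.}

Let $R_a=1+\sum T_c$, where $c$ ranges over the chains in $E$ whose first term is not $a$. The sum of $T_c$ over the chains in $E$ that do begin with $a$ equals $R_{\bar a}T_a$. Thus $B_E=R_a+R_{\bar a}T_a$, and
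$$
B_EJ_a=R_aJ_a+R_{\bar a}J_{\bar a}.
$$
The right-hand side does not change when $a$ and $\bar a$ are interchanged.

\medskip
Now define, for $x,y\in G$,
$$
\beta(x,y)=\la x,y\ra_\phi+\sum_c\la T_cx,y\ra_\phi ,
$$
where $c$ ranges over all chains. By (\ref{orth}), only chains from $x$ to $y$ contribute, and there are finitely many of them by Lemma \ref{chains} (a). Since $J_{ga}=gJ_a$, we have $\beta(gx,gy)=\beta(x,y)$ for all $g\in G$. Extend $\beta$ sesquilinearly to $\K[G]$. If $u,u'\in\K[G]$ are supported in a finite set $K$, then
\begin{equation}\label{stab}
\beta(u,u')=\la B_Eu,u'\ra_\phi\qquad\text{for every finite }E\supseteq E_K .
\end{equation}
By Claim 1, the function $\psi(g)=\beta(g,1)$ is positive definite, and $\beta=\la\cdot,\cdot\ra_\psi$. By Lemma \ref{chains} (a), $\psi$ agrees with $\phi$ on $F$ and is supported in $S[w]\in\cS$. As $1\in F$, we have $\psi\in\mathcal P_0$. Finally, apply (\ref{stab}) to $u=u'=w\xi_i-\eta_i$ and a set $E$ containing the bond $e_1$. Claim 2 gives $B_Eu=0$, so $\|u\|_\psi=0$.
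\end{proof}

\paragraph{3.3. Proof of Theorem \ref{main}.}
By Propositions \ref{ah} and \ref{lin}, it suffices to prove the following. Let $\mathcal P$ be the closure of $\mathcal P_0$ under pointwise convergence. It is a non-empty compact metrizable space of positive definite functions.

\begin{thm}\label{generic}
Let $G$ be a countable group with a thin family. Then for every $\phi$ in a dense $G_\delta$ subset of $\mathcal P$, the space $H_\phi$ is infinite-dimensional, and the representation of $G$ on $H_\phi$ is faithful and has dense image in the group of all surjective linear isometries of $H_\phi$.
\end{thm}

\begin{proof}
For $g\ne1$ and $k\in\mathbb N$, let $O(g,k)$ be the set of $\phi\in\mathcal P$ for which there are $x_1,\ldots,x_k\in G$ such that $x_1,\ldots,x_k,gx_1$ are linearly independent in $H_\phi$. This set is open, and it contains $\mathcal P_0$ by Lemma \ref{powers}. If $\phi$ lies in all $O(g,k)$, then $H_\phi$ is infinite-dimensional and the representation is faithful.

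Say that a $k$-tuple in $\K[G]$ is \emph{$\e$-orthonormal} for $\phi$ if its Gram matrix is within $\e$ of the identity in the operator norm. This is a closed condition on $\phi$. For $k$-tuples $\xi,\eta$ and $\e\in(0,1)$, let $O(\xi,\eta,\e)$ be the set of $\phi\in\mathcal P$ such that either one of $\xi,\eta$ is not $\e$-orthonormal, or there is $w\in G$ with
$$
\|w\xi_i-\eta_i\|_\phi<3\e,\qquad i=1,\ldots,k .
$$
This set is open, and we claim that it is dense.

It suffices to approximate a function $\phi\in\mathcal P_0$ for which $\xi$ and $\eta$ are both $\e$-orthonormal. By polar decomposition there are orthonormal tuples $\xi',\eta'$ in the spans of $\xi,\eta$ with $\|\xi_i'-\xi_i\|_\phi\le\e$ and $\|\eta_i'-\eta_i\|_\phi\le\e$. Let $F$ be any finite set so large that these norms depend only on $\phi|_F$. Applying Proposition \ref{glue} to $\xi'$ and $\eta'$, we obtain $w\in G$ and $\psi\in\mathcal P_0$ with $\psi|_F=\phi|_F$ and $\|w\xi_i-\eta_i\|_\psi\le2\e$. This proves the claim.

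Intersect all sets $O(g,k)$ and all sets $O(\xi,\eta,\e)$ in which $\e$ is rational and $\xi,\eta$ have coefficients in $\K\cap\mathbb Q(i)$. By Baire's theorem we obtain a dense $G_\delta$ set. Let $\phi$ belong to it, let $(u_i)$ and $(u_i')$ be orthonormal $k$-tuples in $H_\phi$, and let $\e\in(0,1)$ be rational. There are $\e$-orthonormal tuples $\xi,\eta$ with coefficients in $\K\cap\mathbb Q(i)$ such that $\|\xi_i-u_i\|<\e$ and $\|\eta_i-u_i'\|<\e$. Hence $\|wu_i-u_i'\|<5\e$ for some $w\in G$ and all $i$. Thus the image of $G$ is dense.
\end{proof}

\section{Measure preserving actions with dense image}

\paragraph{4.1. Measures with thin dependence.}
We keep the assumption that $G$ has a thin family $\cS$. Let $G$ act on $X=\{0,1\}^G$ by $(gx)(h)=x(g^{-1}h)$, and on functions by $(gf)(x)=f(g^{-1}x)$. A function is \emph{$K$-local} if it depends only on the coordinates in a finite set $K\subseteq G$. In this case $gf$ is $gK$-local. A function is \emph{local} if it is $K$-local for some $K$.

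A probability measure $\mu$ on $X$ is \emph{$S$-dependent} if, for all finite $K,L\subseteq G$ with $K^{-1}L\cap S=\emptyset$, the restrictions $x|_K$ and $x|_L$ are independent. Let $\mathcal M_0$ be the set of $G$-invariant probability measures that are $S$-dependent for some $S\in\cS$ and for which $x(1)$ is uniformly distributed. It contains the uniform Bernoulli measure.

\paragraph{4.2. Riesz products.}
The role of the sum over chains is now played by an analogue of the classical Riesz product, with one factor for each bond.

\begin{prop}\label{riesz}
Let $\mu\in\mathcal M_0$ and let $K_0\subseteq G$ be finite. Let $P,Q\colon X\to\{1,\ldots,k\}$ be local functions with distributions $p,q$ under $\mu$, and let $\lambda$ be a probability measure on $\{1,\ldots,k\}^2$ with marginals $p$ and $q$. Then there are $\mu'\in\mathcal M_0$ and $w\in G$ such that $\mu'$ agrees with $\mu$ on $K_0$-local functions and the pair $(wP,Q)$ has distribution $\lambda$ under $\mu'$.
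\end{prop}

\begin{proof}
We may assume that $1\in K_0$. Let $\mu$ be $S_0$-dependent, where $S_0\in\cS$, and let $P$ and $Q$ be $D$-local, where $D$ is finite and symmetric. Choose $w$ by (T$_2$) for $S=DS_0D$ and $F=K_0^{-1}K_0$. We will use the following consequence of the choice of $S$.

\begin{enumerate}
\item[($*$)] If no element of a finite set $K$ is adjacent to an element of a finite set $L$, then $x|_{KD}$ and $x|_{LD}$ are independent under $\mu$.
\end{enumerate}

Put $h(i,j)=\lambda(i,j)/(p_iq_j)-1$ if $p_iq_j>0$, and $h(i,j)=0$ otherwise. Then
\begin{equation}\label{mean}
1+h\ge0,\qquad \sum_ih(i,j)p_i=0\ \text{ for all }j,\qquad \sum_jh(i,j)q_j=0\ \text{ for all }i .
\end{equation}
Attach the random variable $\gamma Q$ to the end $(\gamma,0)$ and the variable $\gamma wP$ to the end $(\gamma,1)$. The variable attached to an end $a$ is $[a]D$-local. For the bond $e=e_\gamma$, let $h_e=h(\gamma wP,\gamma Q)$.

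Let $f$ be $K$-local and let $E$ be a finite set of bonds. Suppose that $E$ has a leaf that is adjacent to no element of $K$. By ($*$), the variable attached to this leaf is independent of the collection formed by $f$ and the variables attached to the other ends of $E$. Integrating it out and using (\ref{mean}), we get
\begin{equation}\label{vanish}
\int f\prod_{e\in E}h_e\,d\mu=0 .
\end{equation}
If $E$ has no such leaf, then $E\subseteq E_K$ by Lemma \ref{chains} (c). Thus (\ref{vanish}) holds whenever $E\not\subseteq E_K$.

Consider the non-negative measures
$$
\mu_E=\prod_{e\in E}(1+h_e)\cdot\mu .
$$
Expanding the product and using (\ref{vanish}), we see that for $K$-local $f$
\begin{equation}\label{stable}
\int f\,d\mu_E=\int f\,d\mu_{E_K}\qquad\text{for every finite }E\supseteq E_K .
\end{equation}
The case $K=\emptyset$ shows that each $\mu_E$ is a probability measure. The sets $E_K$ are finite, so (\ref{stable}) shows that the net $(\mu_E)$ converges weakly to a probability measure $\mu'$. This measure is invariant since $g_*\mu_E=\mu_{gE}$. By the choice of $F$ we have $E_{K_0}=\emptyset$, so $\mu'$ and $\mu$ agree on $K_0$-local functions. In particular, $x(1)$ is uniform under $\mu'$.

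Next, let $f$ be $K$-local and $f'$ be $L$-local, where $K^{-1}L\cap S[w]=\emptyset$. By (\ref{stable}) and Lemma \ref{chains} (e),
$$
\int ff'\,d\mu'=\int\Big(f\prod_{e\in E_K}(1+h_e)\Big)\Big(f'\prod_{e\in E_L}(1+h_e)\Big)\,d\mu .
$$
The first factor is $K^+D$-local and the second is $L^+D$-local. They are independent by Lemma \ref{chains} (e) and ($*$), so the integral equals $\int f\,d\mu'\int f'\,d\mu'$. Hence $\mu'$ is $S[w]$-dependent and belongs to $\mathcal M_0$.

Finally, let $f=\chi(wP,Q)$ for some function $\chi$ on $\{1,\ldots,k\}^2$. Let $E'$ be a non-empty finite set of bonds not containing $e_1$. By Lemma \ref{chains} (d), some end of $E'$ is a leaf of $E'\cup\{e_1\}$. Integrating out its variable gives
$$
\int f\,(1+h_{e_1})\prod_{e\in E'}h_e\,d\mu=0 .
$$
Therefore $\int f\,d\mu'=\int f\,(1+h_{e_1})\,d\mu$. The variables $wP$ and $Q$ are independent under $\mu$ by Lemma \ref{chains} (b) and ($*$). So the last integral equals $\sum\chi(i,j)\lambda(i,j)$, as required.
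\end{proof}

\paragraph{4.3. Proof of Theorem \ref{pmp}.}
Let $\mathcal M$ be the weak closure of $\mathcal M_0$. We show that a generic measure in this compact metrizable space has the required properties.

For $g\ne1$, let $X_g$ be the set of fixed points of $g$. Let $\mu\in\mathcal M_0$. By Lemma \ref{powers}, there is $w$ such that the coordinates $x(w^j)$, $x(gw^j)$, $j\ge1$, are jointly independent and uniform. On $X_g$ we have $x(gw^j)=x(w^j)$ for all $j$, so $\mu(X_g)=0$. Since $X_g$ is closed, the sets $\{\mu\in\mathcal M\mid\mu(X_g)<1/k\}$ are open, and we have just shown that they are dense. For $\mu$ in all of these sets, the action is essentially free. Then $\mu$ has no atoms, as $G$ is infinite.

For local functions $P,Q\colon X\to\{1,\ldots,k\}$, let $d_\mu(P,Q)=\frac12\sum_i|p_i-q_i|$, where $p$ and $q$ are their distributions under $\mu$. For rational $\e>0$, consider the open set
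$$
\{\mu\in\mathcal M\mid \mu(wP\ne Q)<d_\mu(P,Q)+\e\ \text{ for some } w\in G\}.
$$
There is a coupling $\lambda$ of $p$ and $q$ that gives mass exactly $d_\mu(P,Q)$ to the complement of the diagonal. So this set is dense by Proposition \ref{riesz}.

By Baire's theorem, some $\mu$ belongs to all of the countably many dense open sets described above. Let $T\in\Aut(X,\mu)$, let $R\colon X\to\{1,\ldots,k\}$ be measurable, and let $\e>0$ be rational. Choose local functions $P$ and $Q$ with $\mu(P\ne R)<\e$ and $\mu(Q\ne R\circ T^{-1})<\e$. Then $d_\mu(P,Q)<2\e$, so $\mu(wP\ne Q)<3\e$ for some $w\in G$. It follows that
$$
\mu(R\circ w^{-1}\ne R\circ T^{-1})<5\e .
$$
Thus the image of $G$ is dense in $\Aut(X,\mu)$. In view of Propositions \ref{ah} and \ref{lin}, this proves the theorem. \qed

\section{Applications and an obstruction}

\paragraph{5.1. Proof of Corollary \ref{maincor}.}
(a) The group $SL_3(\Z)$ is finitely presented, has property (T), and is Zariski dense in $PSL_3(\R)=SL_3(\R)$.

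(b) Suppose that $K(G)=\{1\}$. Then Theorems \ref{main} and \ref{pmp} apply. By the definition of the sets $O(g,k)$, no non-trivial element acts as a scalar in the representation constructed in Section 3.3, so $G$ embeds densely in $PU(\ell^2)$ as well. Conversely, a finite normal subgroup of a dense subgroup of a Hausdorff group is normal in the whole group. The groups $PU(\ell^2)$ and $\Aut(X,\mu)$ are connected and have trivial center, so they have no non-trivial finite normal subgroups.

(c) Take the action from Theorem \ref{pmp}. The representation of $\Aut(X,\mu)$ on $L^2_0(X,\mu)$ is continuous and irreducible \cite{Gla}, so its restriction to $G$ is irreducible. The Markov operator of a self-joining commutes with $G$ and preserves $L^2_0(X,\mu)$, and hence acts on this space as a scalar $t$. The joining is therefore $t\Delta+(1-t)\,\mu\otimes\mu$, where $\Delta$ is the diagonal joining. Since $\Delta$ and $\mu\otimes\mu$ are mutually singular, $t\in[0,1]$. \qed

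\paragraph{5.2. Proof of Proposition \ref{Sp}.}
Symplectic groups satisfy identities with constants, as was shown by Tomanov \cite{Tom}; we use one of the kind considered in \cite{BST}. Let $\omega$ be the symplectic form and let $k\in Sp_{2n}(\Z)$ be a non-trivial transvection. Let $g\in Sp_{2n}(\Z)$ act as $-1$ on one coordinate hyperbolic plane and as $1$ on the others. Since $g^2=1$, we have $\omega(v,gv)=\omega(gv,v)$, and so $\omega(v,gv)=0$ for every $v$. Hence transvections along $v$ and along $gv$ commute. In other words,
\begin{equation}\label{id}
h=xkx^{-1}\quad\text{commutes with}\quad ghg
\end{equation}
for all $x\in PSp_{2n}(\Z)$. As $n\ge2$, neither $g$ nor $k$ is central in $PSp_{2n}(\Z)$. If this group is dense in a Hausdorff topological group, then (\ref{id}) holds for all $x$ in the latter. We show that this is impossible in our two cases.

{\it Case 1: $U(\ell^2)$.} The involution $g$ is not scalar, so there is a unit vector $u$ with $\la gu,u\ra=1/2$. The operator $k$ is not scalar, so it has a non-zero spectral projection with infinite-dimensional kernel. Choose $x$ so that the range of the corresponding spectral projection $\Pi$ of $h$ is the sum of $\mathbb Cu$ and a subspace orthogonal to both $u$ and $gu$. Then $\Pi u=u$ and $\Pi gu=u/2$. By (\ref{id}), $\Pi$ commutes with $\Pi'=g\Pi g$. However, $\Pi\Pi'gu=u/2$, while $\Pi'\Pi gu=gu/4$.

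{\it Case 2: $\Aut(X,\mu)$.} A non-trivial transformation moves some set of positive measure off itself. So for a sufficiently small $\alpha>0$ there are sets $A_1,\ldots,A_4$ of measure $\alpha$ such that all $A_i$ and $kA_i$ are disjoint, and sets $B_1,\ldots,B_5$ of measure $\alpha$ such that all $B_i$ and $gB_i$ are disjoint. Choose $x$ that maps the four pairs $(A_i,kA_i)$ to
$$
(B_1,B_2),\quad (gB_1,B_3),\quad (gB_2,B_4),\quad (gB_3,B_5).
$$
Then $h$ maps the first set of each of these pairs onto the second. Hence $h\cdot ghg$ maps $gB_1$ onto $B_4$, while $ghg\cdot h$ maps it onto $gB_5$. This contradicts (\ref{id}). \qed

\section{Open questions}

The only obstruction used in Proposition \ref{Sp} is an identity with constants. It is natural to ask whether linear groups have any other.

\begin{ques}
Let $G$ be a non-trivial finitely generated linear group that satisfies no non-trivial identity with constants. Does $G$ embed densely in $U(\ell^2)$? Does it have a thin family?
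\end{ques}

A group with a thin family contains elements of infinite order, so our method says nothing about the next question.

\begin{ques}
Does $U(\ell^2)$ have a dense torsion subgroup with property (T)?
\end{ques}

In Proposition \ref{riesz} it is essential that the factors $1+h_e$ commute. We do not know a substitute for this when the probability space is replaced by a non-commutative one.

\begin{ques}
Does $SL_3(\Z)$ embed densely in the automorphism group of the hyperfinite ${\rm II}_1$ factor?
\end{ques}

\end{document}
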